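\documentclass[11pt,oneside]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\X}{\mathfrak X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Cas}{\operatorname{Cas}}

\begin{document}

\title[Integration of Lie algebras of vector fields]
{Integration of hamiltonian and transitive Lie algebras of vector fields}
\author{Claude}
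\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the hamiltonian diffeomorphisms of an \emph{arbitrary} compact
Poisson manifold form a regular Fr\'echet--Lie group, modelled on the smooth
functions modulo the Casimirs. The same construction, which rests on the
lifting of paths and homotopies, proves Cartan's closed subgroup theorem for
infinitesimally transitive groups of diffeomorphisms of a compact manifold.
An example shows that the Casimirs need not have a closed complement, so that
charts cannot be obtained by normalizing hamiltonians.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Two classical theorems supply most finite dimensional Lie groups: a closed
subgroup of a Lie group is a Lie group, and so is the quotient by a closed
normal subgroup. Both are proved in the exponential chart, where the subgroup
becomes a linear subspace. The diffeomorphisms of a compact manifold $M$ also
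form a Lie group $\Diff(M)$, but its exponential map is not a chart, and no
general substitute for the two theorems is available (see
\cite{GN26,Milnor,Neeb}). Groups of diffeomorphisms have therefore been
treated one geometry at a time. We will be concerned with two families for
which the existence of a Lie group structure has remained open.

The first consists of the hamiltonian groups $\Ham(M,\pi)$ of Poisson
manifolds. The symplectic case is classical \cite{RS}, and Rybicki
\cite{Ryb1} studied Poisson structures of constant rank. When $(M,\pi)$ is
integrable, the lagrangian bisections of a symplectic groupoid form a Lie
group acting on $M$ \cite{Ryb2} (see also \cite{SW}), but the kernel of this
action is in general infinite dimensional. The strongest results that we know
are those of Smilde \cite{Smilde}. He obtained Lie groups of Poisson
diffeomorphisms for log-symplectic, elliptic, scattering and cosymplectic
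structures, and Lie groups of locally hamiltonian diffeomorphisms under a
generic nondegeneracy assumption, which makes the kernel discrete. For a
general Poisson manifold there may be no symplectic groupoid. Moreover, one
has to divide by the space $\Cas(M,\pi)$ of Casimir functions, which may be
uncomplemented (Section \ref{sec:example}). For Banach--Lie groups such
quotients are handled with the exponential chart \cite{GN03}, the very tool
that is missing here.

The second family consists of the closed subgroups of $\Diff(M)$ whose
infinitesimal generators span every tangent space. These include the symmetry
groups of all infinitesimally homogeneous geometric structures. Lie group
structures are known for volume, symplectic and contact forms, and for other
groups whose defining equations can be analyzed by Hodge theory or by a normal
form \cite{EM,Hamilton,KM,Omori}. To our knowledge, there has been no theorem
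for such groups that makes no assumption on the defining equations.

We settle both problems. For every compact Poisson manifold, $\Ham(M,\pi)$ is
a regular Fr\'echet--Lie group with Lie algebra $C^\infty(M)/\Cas(M,\pi)$, and
the locally hamiltonian group is a regular Fr\'echet--Lie group as well
(Theorem \ref{thm:ham}). No assumption is made on the rank, the singularities
or the integrability of $\pi$. Every closed, infinitesimally transitive
subgroup of $\Diff(M)$ is a regular Fr\'echet--Lie group, and so is each of
its closed normal subgroups (Theorem \ref{thm:closed}). Both statements follow
from a single integration result, Theorem \ref{thm:main}.

Our strategy comes from the work of Cattaneo, Dherin and Weinstein \cite{CDW}.
They show that a complete comorphism of Lie algebroids lifts the paths and
homotopies of \cite{CaF,CF}, and they deduce from this that the immersion
integrating the comorphism is injective. (Related lifting properties of
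Poisson maps are due to Caseiro and Fernandes \cite{CasF}.) We apply this
scheme to a comorphism from $TU$ to $\g$, where $\g$ is an infinite
dimensional Lie algebra and $U\subset\g$ is the domain of the chart that we
hope to build. Path lifting will give the group law in this chart, and
homotopy lifting will identify the fibres of the map $U\to\Diff(M)$.

In Fr\'echet spaces, however, even short paths need not lift. The main work is
to find a comorphism for which they do and which respects the Casimirs. We
obtain it from a geodesic equation, in the spirit of Ebin and Marsden
\cite{EM}, whose quadratic term is a paraproduct in the sense of Bony
\cite{Bony}. The new observation is that the low frequency factor of a
paraproduct need not be smooth. It is therefore enough to split off the
Casimirs in \emph{one} Sobolev space, where this is always possible.

We consider compact manifolds only. The Lie topologies that we construct may
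be finer than the topology induced from $\Diff(M)$; M\u{a}rcu\c{t}'s example
\cite{Marcut} of a Poisson diffeomorphism group that is not locally
path-connected illustrates the defects of the induced topology. We do not
claim that the group of \emph{all} Poisson diffeomorphisms always integrates
the Lie algebra of Poisson vector fields.

\section{Lie algebras of tensor fields}

Throughout, $M$ is a compact manifold without boundary of dimension $n\ge1$,
and $I=[0,1]$. We give each vector bundle over $M$ a metric and a metric
connection, and we put $\Lambda=(1+\nabla^*\nabla)^{1/2}$. We write
$\|u\|_k=\|\Lambda^ku\|_{L^2}$ for the norm of the Sobolev space $L^2_k$, and
$|u|_k$ for the $C^k$ norm. The constant implied by $\lesssim$ may depend on
the orders of the norms involved. We have $|u|_k\lesssim\|u\|_{k+n}$. For a
bilinear bundle map, the Leibniz rule and interpolation give
\begin{equation}\label{eq:product}
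\|\langle a,u\rangle\|_k\lesssim |a|_0\|u\|_k+|a|_k\|u\|_0 .
\end{equation}

\subsection{Tame maps}\label{sub:tame}

We use tame spaces and smooth tame maps in the sense of Hamilton
\cite{Hamilton}. Spaces of smooth sections over $M$ are tame, and so are
products and tame direct summands of tame spaces. Compositions of smooth tame
maps are smooth tame. We need the following two theorems.

\begin{itemize}
\item[(T1)] \cite[II.3.1.1]{Hamilton} If a smooth tame family of linear maps
is invertible, and the family of inverses is continuous and tame, then the
family of inverses is smooth tame.
\item[(T2)] \cite[III.1.1.1]{Hamilton} (Nash--Moser.) Let $P$ be a smooth tame
map from an open subset of a tame space to a tame space. If its derivative is
everywhere invertible, with a smooth tame family of inverses, then $P$ is
locally invertible, and its local inverses are smooth tame.
\end{itemize}

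If $F$ is tame, so is $C^0(I,F)$ with the norms
$\|\alpha\|_k=\max_t\|\alpha_t\|_k$. Indeed, for Hamilton's model spaces
$\Sigma(B)$, the space $C^0(I,\Sigma(B))$ is tamely isomorphic to
$\Sigma(C^0(I,B))$. Hence $C^1(I,F)\cong F\times C^0(I,F)$ is tame too. A
smooth tame map, applied at each time $t$, induces smooth tame maps on
continuous paths and on $C^1$ paths. To see the tameness of a given
derivative, one covers the compact image of a path by finitely many open sets
on which a tame estimate holds.

\subsection{Lie groups}

A Lie group is \textbf{regular} \cite{Milnor} if every smooth path in its Lie
algebra is the right logarithmic derivative of a smooth path starting at the
identity, whose endpoint depends smoothly on the given path. The group
$\Diff(M)$ is regular. We identify its Lie algebra with $\X(M)$, with the
usual change of sign in the bracket. We will use three standard facts.

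\begin{itemize}
\item[(G1)] \cite[Theorem II.2.1]{Neeb} Let a subset of a group, containing
the identity, be identified with an open set in a Fr\'echet space. Suppose
that multiplication, inversion and each conjugation take a neighborhood of the
identity smoothly into this subset. Then the group has a unique Lie group
structure for which the identification is a chart near the identity.
\item[(G2)] If $q:F\to F/Z$ is a quotient map of Fr\'echet spaces and $O$ is
open in $F$, a map $P$ on $q(O)$ is smooth as soon as $P\circ q|_O$ is.
Indeed, $q$ and its cartesian powers are open, so the iterated directional
derivatives of $P\circ q$ descend to continuous maps.
\item[(G3)] For such $q$, the map $C^\infty(I,F)\to C^\infty(I,F/Z)$ is
surjective, hence a quotient map. This holds because
$C^\infty(I,F)=C^\infty(I)\widehat\otimes_\pi F$, and completed projective
tensor products preserve surjections of Fr\'echet spaces \cite{Treves}.
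\end{itemize}

\subsection{Admissible Lie algebras}

Let $V$ be a tensor bundle over $M$, let $\rho:V\to TM$ be a bundle map, and
let $\g\subset\Gamma(V)$ be a linear subspace. Put
\[
[\alpha,\beta]=\mathcal L_{\rho\alpha}\beta,\qquad
\z=\{\alpha\in\g:\rho\alpha=0\}.
\]
For $\alpha\in C^0(I,\g)$, let $g^\alpha_t$ be the flow of the time-dependent
vector field $\rho\alpha_t$, with $g_0^\alpha=\id$. We call $\g$
\textbf{admissible} if the following conditions hold.

\begin{itemize}
\item[(A1)] $\g$ is the range of a projection $\Pi$ of $\Gamma(V)$ that is
bounded for each norm $\|\cdot\|_k$, $k\geq0$.
\item[(A2)] $[\alpha,\beta]=-[\beta,\alpha]$ for $\alpha,\beta\in\g$, and
$\mathcal L_{\rho\beta}z=0$ for $z\in\z$ and $\beta\in\Gamma(V)$.
\item[(A3)] The flows $g^\alpha_t$ preserve $\g$ and the tensor $\rho$.
\end{itemize}

By (A1), $\g$ is closed and tame. Differentiating (A3), we see that $\g$ is
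closed under the bracket and that $\rho[\alpha,\beta]=[\rho\alpha,\rho\beta]$.
The Jacobi identity follows. Thus $\g$ is a Lie algebra, $\z$ is a closed
central subspace, and $\rho$ is an action of $\g$ on $M$. In the language of
\cite{CDW}, this action is a complete comorphism from $TM$ to $\g$.

\begin{example}\label{ex:poisson}
Let $\pi$ be a Poisson structure, $V=T^*M$ and $\rho=\pi^\sharp$. Let $\g$ be
either the space of exact $1$-forms or that of closed $1$-forms. The Hodge
decomposition gives (A1). If $\beta$ is closed, then
$\mathcal L_{\rho\alpha}\beta=d(\pi(\alpha,\beta))$ for every $1$-form
$\alpha$, which gives (A2). Finally, $\pi^\sharp\alpha$ preserves $\pi$ when
$\alpha$ is closed, and every diffeomorphism preserves $\g$. This gives (A3).
\end{example}

\section{An example}\label{sec:example}

One might hope to find charts for $\Ham(M,\pi)$ by choosing a hamiltonian for
each hamiltonian vector field, as one does on a symplectic manifold by
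requiring mean value zero. The derivative of a smooth choice would be a
continuous linear operator $P$ on $C^\infty(M)$ that kills the Casimirs and
for which $Pf-f$ is always a Casimir. We show that there may be no such
operator, even on a surface. The argument is the usual obstruction to linear
extension of Whitney functions \cite{Tidten}.

In a coordinate patch of a closed surface, let $D_\nu$, for $\nu\ge10$, be the
open disc with center $p_\nu=(1/\nu,0)$ and radius $e^{-\nu}$. Let
$\pi=u\,\partial_x\wedge\partial_y$, where the smooth function $u$ is nonzero
exactly on $\bigcup D_\nu$. The Casimirs are the functions that are constant
on each $D_\nu$.

Suppose that $P$ exists. Choose $k$ with $|Pf|_0\lesssim|f|_k$, put $N=k+1$,
and choose $l$ with $|Pf|_{2N}\lesssim|f|_l$. Let $\chi$ be a cutoff function
equal to $1$ on the unit disc and supported in the disc of radius $2$. For
$e^{-\nu}\le\varepsilon\le1/(8\nu^2)$, the functions
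\[
(x-1/\nu)^N\,\chi\big(((x,y)-p_\nu)/\varepsilon\big)
\]
agree on $D_\nu$ and vanish on the other discs. They therefore have a common
image $F_\nu$ under $P$. The two extreme values of $\varepsilon$ give
$|F_\nu|_0\lesssim e^{-\nu}$ and $|F_\nu|_{2N}\lesssim\nu^{2l}$. By
interpolation, $|F_\nu|_N^2\lesssim e^{-\nu}\nu^{2l}$ tends to $0$. This is
impossible, since $\partial_x^NF_\nu=N!$ on $D_\nu$.

\section{Path construction}

From now on, $\g$ is admissible. After recalling paths and homotopies, we
attach a distinguished path to each small element of $\g$. This produces a
Maurer--Cartan form on a neighborhood of $0$ in $\g$, for which we prove the
two lifting properties (Propositions \ref{prop:path} and
\ref{prop:homotopy}).

\subsection{Paths and homotopies}

Let $\cP=C^0(I,\g)$ and $\cP^1=C^1(I,\g)$, and set
\[
G(\g)=\{g^\alpha_1:\alpha\in\cP\}\subset\Diff(M).
\]
This is a group. Indeed, $g^\alpha_tg^\beta_t$ is the flow of
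$\alpha_t+(g^\alpha_t)_*\beta_t$, and $(g_1^\alpha)^{-1}$ is the time-one flow
of the reversed path $\bar\alpha_t=-\alpha_{1-t}$. For $w\in\cP^1$, we have
\begin{equation}\label{eq:pullback}
\frac d{dt}(g^\alpha_t)^*w_t=(g^\alpha_t)^*\big(\dot w_t+[\alpha_t,w_t]\big).
\end{equation}
Hence, for $v\in\cP$, the equation $\dot w+[\alpha,w]=v$ has exactly one
solution in $\cP^1$ with a given initial value.

The \textbf{variation} of a smooth family $s\mapsto\alpha(s)\in\cP$ is the
solution $\beta$ of
\begin{equation}\label{eq:variation}
\dot\beta+[\alpha,\beta]=\partial_s\alpha,\qquad\beta_0=0 .
\end{equation}
The family is a \textbf{homotopy} if $\beta_1=0$ for all $s$; this is the
notion used in \cite{CDW,CF}. The vector field
$Y_t=(\partial_sg^\alpha_t)\circ(g^\alpha_t)^{-1}$ satisfies
$\dot Y+[\rho\alpha,Y]=\partial_s\rho\alpha$ and $Y_0=0$. So does $\rho\beta$,
and therefore
\begin{equation}\label{eq:endpoint}
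\partial_sg_1^\alpha=(\rho\beta_1)\circ g_1^\alpha .
\end{equation}

\subsection{A paraproduct}

Fix $r=n+4$. The next proposition provides a symmetric bilinear map that
vanishes on $\z$ and agrees with the bracket up to terms of negative order in
the second argument.

\begin{prop}\label{prop:para}
There is a tame bilinear map $T:\g\times\g\to\g$ with the following
properties.
\begin{enumerate}
\item $T(\alpha,\beta)=0$ if $\alpha\in\z$ or $\beta\in\z$.
\item The map $L(\alpha,\beta)=T(\alpha,\beta)+T(\beta,\alpha)-[\alpha,\beta]$
satisfies, for $k\ge r$,
\begin{equation}\label{eq:L}
\|L(\alpha,\beta)\|_k\lesssim
\|\alpha\|_r\|\beta\|_{k-1}+\|\alpha\|_{k+r}\|\beta\|_r .
\end{equation}
\item $\|T(\alpha,\alpha)\|_0\lesssim\|\alpha\|_r\|\rho\alpha\|_0$.
\end{enumerate}
\end{prop}

\begin{proof}
On any bundle, let $S_j$ ($j\ge0$) be the spectral projection of $\Lambda$ for
the interval $[1,2^j]$. Put $S_{-1}=0$ and $\Delta_j=S_j-S_{j-1}$. Uniformly
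in $j$, we have $\|\Delta_ju\|_l\lesssim2^{j(l-m)}\|u\|_m$ for all $l$ and
$m$. The same bound holds for $S_j$ if $l\ge m$, and for $1-S_j$ if $l\le m$.

The Lie derivative is a pointwise bilinear expression in the $1$-jets of its
arguments. We may thus write
$-\mathcal L_{\rho\beta}\alpha=\langle j^1\alpha,D\beta\rangle$, where
$D\beta=j^1(\rho\beta)$. Let $Q$ be the orthogonal projection of the Hilbert
space $L^2_r(V)$ onto the orthogonal complement of $\z$. For $\alpha\in\g$,
put $a=j^1(Q\alpha)\in L^2_{n+3}$. This section need not be smooth. However,
$\alpha-Q\alpha$ is a $C^1$ limit of elements of $\z$, so (A2) gives
\begin{equation}\label{eq:rough}
\langle a,D\beta\rangle=\langle j^1\alpha,D\beta\rangle
\qquad\text{for all }\beta\in\Gamma(V).
\end{equation}
For $\beta\in\g$, both sides equal $[\alpha,\beta]$. With $A=\|\alpha\|_r$,
the Sobolev inequality gives, for $l\ge0$ and $k\ge3$,
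\begin{gather*}
|\Delta_ja|_l\lesssim2^{j(l-3)}A,\qquad |a-S_ja|_0\lesssim2^{-3j}A,\\
|S_ja|_0\lesssim A,\qquad |S_ja|_k\lesssim2^{j(k-3)}A .
\end{gather*}
We define
\[
T_0(\alpha,\beta)=\sum_{j\ge0}\langle S_ja,\Delta_jD\beta\rangle,
\qquad T=\Pi\circ T_0 .
\]
By \eqref{eq:product}, the $j$-th term has $k$-th norm
$\lesssim2^{-j}A\|\beta\|_{k+2}$. The series therefore converges in
$\Gamma(V)$, and
\begin{equation}\label{eq:T}
\|T(\alpha,\beta)\|_k\lesssim\|\alpha\|_r\|\beta\|_{k+2}\qquad(k\ge3).
\end{equation}
Property (1) holds because $a=0$ for $\alpha\in\z$, and $D\beta=0$ for
$\beta\in\z$.

To prove (2), put $c_j=S_jD\beta-DS_j\beta$ and
$W_ju=\langle S_ja-j^1\alpha,Du\rangle$. Since $\beta$ is smooth, every norm
of $c_j$ decays faster than any power of $2^{-j}$. Summation by parts gives
\begin{align}
T_0(\alpha,\beta)-[\alpha,\beta]
&=\sum_{j\ge0}W_j\Delta_j\beta
 +\sum_{j\ge0}\langle S_ja,c_j-c_{j-1}\rangle\notag\\
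&=\sum_{j\ge0}W_j\Delta_j\beta
 -\sum_{j\ge0}\langle\Delta_{j+1}a,c_j\rangle .\label{eq:twosums}
\end{align}
Here $W_j$ is a first order differential operator with smooth coefficients,
whose $C^k$ norms are $\lesssim2^{j(k-3)}A+|\alpha|_{k+1}$. By
\eqref{eq:rough}, we also have $W_ju=\langle S_ja-a,Du\rangle$, so the $C^0$
norms of these coefficients are $\lesssim2^{-3j}A$. Hence
\begin{align*}
\|W_j\Delta_j\beta\|_k
&\lesssim2^{-3j}A\|\Delta_j\beta\|_{k+1}
 +\big(2^{j(k-3)}A+|\alpha|_{k+1}\big)\|\Delta_j\beta\|_1\\
&\lesssim2^{-j}\big(A\|\beta\|_{k-1}+|\alpha|_{k+1}\|\beta\|_2\big).
\end{align*}
The definition of $c_j$ gives $\|c_j\|_k\lesssim2^{2j}\|\beta\|_{k-1}$. The
identity $c_j=D(1-S_j)\beta-(1-S_j)D\beta$ gives
$\|c_j\|_0\lesssim2^{j(2-k)}\|\beta\|_{k-1}$. By \eqref{eq:product},
\[
\|\langle\Delta_{j+1}a,c_j\rangle\|_k\lesssim2^{-j}A\|\beta\|_{k-1}.
\]
We sum these bounds in \eqref{eq:twosums} and apply $\Pi$, which fixes
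$[\alpha,\beta]$. This bounds $T(\alpha,\beta)-[\alpha,\beta]$ by the right
side of \eqref{eq:L}. The remaining term $T(\beta,\alpha)$ is bounded by
\eqref{eq:T}.

For (3), note that $\langle a,D\alpha\rangle=[\alpha,\alpha]=0$, so that
\[
T_0(\alpha,\alpha)=\sum_j\langle S_ja-a,\Delta_jD\alpha\rangle .
\]
Since $\|\Delta_jD\alpha\|_0\lesssim2^j\|j^1(\rho\alpha)\|_{-1}
\lesssim2^j\|\rho\alpha\|_0$, the $j$-th term has $L^2$ norm
$\lesssim2^{-2j}A\|\rho\alpha\|_0$. It remains to sum and apply $\Pi$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $e,\tau\in\{0,1\}$. For $\alpha,v\in\cP$ and $u\in\g$, the problem
\[
\dot w+[\alpha,w]+eL(\alpha,w)=v,\qquad w_\tau=u,
\]
has a unique solution $w\in\cP^1$, which is a smooth tame function of
$(\alpha,u,v)$. For $k\ge r$, uniformly for $\|\alpha\|_{2r}$ bounded,
\begin{equation}\label{eq:energy}
\|w\|_k\lesssim\|u\|_k+\|v\|_k+\|\alpha\|_{k+r}\big(\|u\|_r+\|v\|_r\big).
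\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:pullback} and \eqref{eq:L}, the problem becomes a linear ordinary
differential equation for $(g_t^\alpha)^*w_t$, whose coefficient preserves
$\g$ and is bounded for each norm $\|\cdot\|_k$ with $k\ge r$. Picard
iteration converges on $I$ in all these norms. This gives existence and
uniqueness.

Let $(\cdot,\cdot)_k$ be the Sobolev inner product defined by the covariant
derivatives of order at most $k$; its norm is equivalent to $\|\cdot\|_k$. For
a vector field $X$ and a section $u$, we have the usual energy inequality
\[
|(\mathcal L_Xu,u)_k|\lesssim\big(|X|_1\|u\|_k+|X|_{k+1}\|u\|_0\big)\|u\|_k .
\]
(Integrate the terms $(\nabla_X\nabla^lu,\nabla^lu)$ by parts, and interpolate
in the others.) Together with \eqref{eq:L}, it gives
\[
\Big|\frac d{dt}(w_t,w_t)_k\Big|\lesssim
\big(\|\alpha\|_r\|w_t\|_k+\|\alpha\|_{k+r}\|w_t\|_r+\|v\|_k\big)\|w_t\|_k .
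\]
Gronwall's lemma, applied first with $k=r$ and then with general $k$, yields
\eqref{eq:energy}. The equation then gives a tame estimate for $\dot w$.

If $w'$ is the solution for $(\alpha',u',v')$, then $w'-w$ solves the problem
with coefficient $\alpha'$, datum $u'-u$, and right side
$v'-v-[\alpha'-\alpha,w]-eL(\alpha'-\alpha,w)$. By \eqref{eq:energy}, the
solution depends continuously on $(\alpha,u,v)$. By (T1), it is smooth tame.
\end{proof}

\subsection{Distinguished paths}

The map $\alpha\mapsto(\alpha_0,\dot\alpha+T(\alpha,\alpha))$ from $\cP^1$ to
$\g\times\cP$ is smooth tame. Its derivative at $\alpha$ is
\[
w\mapsto\big(w_0,\ \dot w+[\alpha,w]+L(\alpha,w)\big).
\]
By Lemma \ref{lem:linear} and (T2), there is a smooth tame map
$f\mapsto\alpha(f)$ from a convex open neighborhood $U$ of $0$ in $\g$ to
$\cP^1$ such that $\alpha(0)=0$ and $\alpha=\alpha(f)$ solves
\begin{equation}\label{eq:geodesic}
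\dot\alpha+T(\alpha,\alpha)=0,\qquad\alpha_0=f .
\end{equation}
The equation shows that $\alpha(f)_t$ is smooth in $(f,t)$. We shrink $U$ so
that $\|\alpha(f)\|_{2r}\le\delta$ on $U$, where $\delta\le1$ is small enough
for the proofs of Proposition \ref{prop:theta} and Lemma \ref{lem:period}.
Define a smooth map
\[
E:U\to\Diff(M),\qquad E(f)=g_1^{\alpha(f)}\in G(\g).
\]

For $f\in U$ and $h\in\g$, let $\theta_fh$ be the value at $t=1$, $s=0$ of the
variation of the family $\alpha(f+sh)$. Explicitly, $\theta_fh=\beta_1$, where
$\alpha=\alpha(f)$ and
\begin{equation}\label{eq:theta}
\begin{aligned}
\dot w+[\alpha,w]+L(\alpha,w)&=0,&\quad w_0&=h,\\
\dot\beta+[\alpha,\beta]&=w,&\quad\beta_0&=0 .
\end{aligned}
\end{equation}
By Lemma \ref{lem:linear}, $\theta$ is a smooth tame $\g$-valued $1$-form on
$U$, and $\theta_0=\id$. If $\gamma$ is a $C^1$ path in $U$, then
\eqref{eq:endpoint} shows that
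\begin{equation}\label{eq:develop}
E(\gamma_t)=g^\xi_t\circ E(\gamma_0),
\qquad\text{where }\xi=\theta_\gamma\dot\gamma .
\end{equation}

\begin{prop}\label{prop:theta}
The form $\theta$ has the following properties.
\begin{enumerate}
\item $\theta_fz=z$ for $z\in\z$. Consequently, $E(f)=E(f')$ whenever
$f-f'\in\z$.
\item $(\partial_{h'}\theta)h-(\partial_h\theta)h'=[\theta h,\theta h']$ for
$h,h'\in\g$, where $\partial_h$ is the derivative in the direction $h$.
\item Each $\theta_f$ is invertible, and the inverses form a smooth tame
family.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $h=z$, the solution of \eqref{eq:theta} is $w_t=z$, $\beta_t=tz$. The
second statement follows from \eqref{eq:develop}, applied to the segment from
$f$ to $f'$.

(2) Let $\beta$ and $\beta'$ be the variations of $\alpha=\alpha(f+sh+s'h')$
with respect to $s$ and $s'$, and put
$C=\partial_{s'}\beta-\partial_s\beta'-[\beta,\beta']$. By
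\eqref{eq:variation} and the Jacobi identity,
\[
\dot C=-[\alpha,\partial_{s'}\beta-\partial_s\beta']
+[[\alpha,\beta],\beta']+[\beta,[\alpha,\beta']]=-[\alpha,C].
\]
Since $C_0=0$, we get $C_1=0$, which is the claim.

(3) By Lemma \ref{lem:linear}, the map $h\mapsto u:=w_1$ defined by the first
line of \eqref{eq:theta} is invertible, with a smooth tame family of inverses.
We may therefore take $u$ as the variable. The path $y_t=\beta_t-tw_t$ solves
\[
\dot y+[\alpha,y]=tL(\alpha,w),\qquad y_0=0 .
\]
Thus $\theta_fh=u+K_fu$, where $K_fu=y_1$ is a smooth tame family of linear
maps. We apply \eqref{eq:energy} to $w$, then \eqref{eq:L}, and then
\eqref{eq:energy} to $y$. Since $\|\alpha\|_{2r}\le\delta\le1$, we obtain
\begin{equation}\label{eq:K}
\begin{aligned}
\|K_fu\|_r&\le C\delta\|u\|_r,\\
\|K_fu\|_k&\lesssim\|u\|_{k-1}+\|\alpha\|_{k+r}\|u\|_r\qquad(k>r),
\end{aligned}
\end{equation}
with constants independent of $f$ and $\delta$. We require $C\delta\le1/2$.

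Let $\g_k$ be the closure of $\g$ in $L^2_k$. By \eqref{eq:K}, $1+K_f$ is
invertible on $\g_r$, and $K_f$ maps $\g_{k-1}$ to $\g_k$ for $k>r$. If
$b\in\g$, the solution $u=b-K_fu$ therefore lies in $\bigcap\g_k=\g$. We have
$\|u\|_r\le2\|b\|_r$, and induction on $k$ gives
\[
\|u\|_k\lesssim\|b\|_k+\|\alpha(f)\|_{k+r}\|b\|_r .
\]
This is a tame estimate. Together with the identity
\[
(1+K_{f'})^{-1}b'-u=(1+K_{f'})^{-1}\big(b'-u-K_{f'}u\big),
\]
it also shows that $u$ is continuous in $(f,b)$. We conclude by (T1).
\end{proof}

\begin{rem}
Parts (2) and (3) say that $\xi\mapsto\theta^{-1}\xi$ is a Lie algebra
homomorphism from $\g$ to the vector fields on $U$, that is, a comorphism from
$TU$ to $\g$. If we had used constant paths in place of \eqref{eq:geodesic},
then $E$ would be the exponential map. Parts (1) and (2) would still hold, but
(3) would fail in general.
\end{rem}

\subsection{Lifting properties}

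Let $\cP^1(U)\subset\cP^1$ be the open set of paths in $U$, and consider the
smooth tame map
\[
\Psi:\cP^1(U)\to\g\times\cP,\qquad
\Psi(\gamma)=(\gamma_0,\theta_\gamma\dot\gamma).
\]
By Proposition \ref{prop:theta}(2), its derivative is
\begin{equation}\label{eq:dPsi}
d\Psi(\gamma)\zeta=\big(\zeta_0,\ \dot\eta+[\xi,\eta]\big),
\qquad\text{where }\xi=\theta_\gamma\dot\gamma,\quad\eta=\theta_\gamma\zeta .
\end{equation}
In particular, $\gamma\mapsto\theta_\gamma\dot\gamma$ takes a smooth family of
paths with fixed endpoints to a homotopy.

\begin{prop}\label{prop:path}
(Path lifting.) There are open neighborhoods of zero $\cO\subset\cP^1(U)$,
$W\subset\g$ and $\cV\subset\cP$ such that $\Psi$ is a diffeomorphism from
$\cO$ onto $W\times\cV$.
\end{prop}

\begin{proof}
By \eqref{eq:dPsi}, the equation $d\Psi(\gamma)\zeta=(h,v)$ has the unique
solution $\zeta=\theta_\gamma^{-1}\eta$, where $\dot\eta+[\xi,\eta]=v$ and
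$\eta_0=\theta_{\gamma_0}h$. This solution is a smooth tame function of
$(\gamma,h,v)$ by Lemma \ref{lem:linear}, Proposition \ref{prop:theta}(3) and
the end of Paragraph \ref{sub:tame}. Now apply (T2) at $\gamma=0$.
\end{proof}

We call the path $(\Psi|_\cO)^{-1}(f,\xi)$ the \textbf{lift} of $\xi$ through
$f$, and we denote its endpoint by $\xi\cdot f$. This is a smooth function of
$(f,\xi)\in W\times\cV$, and \eqref{eq:develop} gives
\begin{equation}\label{eq:action}
E(\xi\cdot f)=g_1^\xi\circ E(f).
\end{equation}

\begin{prop}\label{prop:homotopy}
(Homotopy lifting.) If $\xi(s)$ is a homotopy contained in $\cV$ and $f\in W$,
then $\xi(s)\cdot f$ does not depend on $s$.
\end{prop}

\begin{proof}
Let $\gamma(s)$ be the lift of $\xi(s)$ through $f$, and put
$\eta=\theta_\gamma\partial_s\gamma$. By \eqref{eq:dPsi}, we have
$\dot\eta+[\xi,\eta]=\partial_s\xi$ and $\eta_0=0$. Thus $\eta$ is the
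variation of the homotopy, and $\eta_1=0$. Since $\theta$ is invertible,
$\partial_s\gamma_1=0$.
\end{proof}

\section{The integrating group}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $\g$ be admissible. Let $G$ be a group of diffeomorphisms of $M$ that
contains $G(\g)$ and preserves $\g$ and $\rho$; for instance, $G=G(\g)$. Then
$G$ is a regular Fr\'echet--Lie group with identity component $G(\g)$. The
inclusion of $G$ in $\Diff(M)$ is smooth, and it identifies the Lie algebra of
$G$ with $\rho(\g)\cong\g/\z$, endowed with the quotient topology. The smooth
paths in $G$ that start at the identity are exactly the flows of the smooth
paths in $\g$.
\end{thm}

The last statement characterizes the smooth structure, because a Fr\'echet
manifold is determined by its smooth curves \cite{KM}. In Paragraph
\ref{sub:inj}, we show that $E$ is injective modulo $\z$ near $0$. In
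Paragraph \ref{sub:smooth}, we use it as a chart, and in Paragraph
\ref{sub:reg} we prove regularity.

\subsection{Injectivity}\label{sub:inj}

We begin with the fibre over the identity. The argument is a variant of the
classical lower bound for the periods of a Lipschitz vector field
\cite{Yorke}.

\begin{lem}\label{lem:period}
If $f\in U$ and $E(f)=\id$, then $f\in\z$.
\end{lem}

\begin{proof}
Embed $M$ in some $\R^N$, so that vector fields and diffeomorphisms become
$\R^N$-valued functions on $M$. Let $X_t=\rho\,\alpha(f)_t$, let $g_t$ be its
flow, and put $v_t=\dot g_t=X_t\circ g_t$. Then
\[
\dot v_t=\big(\dot X_t+dX_t(X_t)\big)\circ g_t .
\]
By \eqref{eq:geodesic} and Proposition \ref{prop:para}(3), we have
$\|\dot X_t\|_0\lesssim\delta\|X_t\|_0$. We also have $|X_t|_1\lesssim\delta$.
In particular, the Jacobians of the $g_t$ are bounded above and below by fixed
positive constants. It follows that
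$\|\dot v_t\|_{L^2}\le C\delta\|v_t\|_{L^2}$, with $C$ independent of $f$ and
$\delta$. We require $C\delta<1$.

Since $g_1=g_0$, the mean value of $v$ over $I$ is zero, so that
$v_t=\int_0^1(v_t-v_\tau)\,d\tau$. Hence
$\max_t\|v_t\|_{L^2}\le C\delta\max_t\|v_t\|_{L^2}$, and $v=0$. In particular,
$\rho f=v_0=0$.
\end{proof}

The other fibres are reached by lifting a homotopy, as in
\cite[Section 5.1]{CDW}.

\begin{lem}\label{lem:inj}
There is an open neighborhood $W_1\subset W$ of $0$ such that, for
$f,f'\in W_1$, we have $E(f)=E(f')$ if and only if $f'-f\in\z$.
\end{lem}

\begin{proof}
Choose a convex open neighborhood $\cO_1$ of $0$ in $\cP^1$ with
$\cO_1+\cO_1\subset\cO$. Given small $f$ and $f'$, let $\sigma$ be the segment
from $f$ to $f'$, let $\xi=\theta_\sigma\dot\sigma$, let $\gamma$ be the lift
of $\xi$ through $0$, and put $z=\gamma_1$. These depend continuously on
$(f,f')$ and vanish at $(0,0)$. We can thus choose $W_1$ so that, for
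$f,f'\in W_1$, the paths $\sigma$, $\gamma$, $t\mapsto tz$ and $t\mapsto f$
all lie in $\cO_1$. In particular, $\xi\cdot f=f'$.

Suppose that $E(f)=E(f')$. By \eqref{eq:action}, $g_1^\xi=\id$, and then
$E(z)=\id$. By Lemma \ref{lem:period}, $z\in\z$. The paths
$t\mapsto(1-s)\gamma_t+stz$ lie in $\cO_1$ and have fixed endpoints. Applying
$\Psi$ to them and using Proposition \ref{prop:theta}(1), we obtain a homotopy
in $\cV$ from $\xi$ to the constant path $z$. The lift of this constant path
through $f$ is $t\mapsto f+tz$, since the latter lies in $\cO$. Proposition
\ref{prop:homotopy} now gives $f'=f+z$.

The converse is Proposition \ref{prop:theta}(1).
\end{proof}

\subsection{Smoothness}\label{sub:smooth}

Let $q:\g\to\g/\z$ be the quotient map. By Lemma \ref{lem:inj}, $E$ induces a
bijection from the open set $q(W_1)$ onto a subset of $G$ that contains the
identity. Let $\varphi\in G$. For $f$ and $f'$ close to $0$, equation
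\eqref{eq:action} gives
\begin{align*}
E(f)E(f')&=E\big(\alpha(f)\cdot f'\big),\\
E(f)^{-1}&=E\big(\overline{\alpha(f)}\cdot0\big),\\
\varphi E(f)\varphi^{-1}&=E\big((\varphi_*\alpha(f))\cdot0\big).
\end{align*}
The arguments of $E$ on the right are smooth in $(f,f')$ and vanish at the
origin, so they lie in $W_1$ near the origin. By (G2), multiplication,
inversion and conjugation by $\varphi$ are smooth near $0$ in $q(W_1)$. By
(G1), $G$ is a Lie group modelled on $\g/\z$.

Since $E:U\to\Diff(M)$ is smooth, (G2) shows that the inclusion of $G$ in
$\Diff(M)$ is smooth near the identity, and hence everywhere. Since
$\theta_0=\id$, its differential at the identity is $q(h)\mapsto\rho h$. This
identifies the Lie algebra.

\subsection{Regularity}\label{sub:reg}

If $\xi\in\cP$ is close enough to $0$, its lift $\gamma$ through $0$ stays in
the domain of our chart, and $g_t^\xi=E(\gamma_t)$. Thus $g^\xi$ is a $C^1$
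path in $G$, and its endpoint is a smooth function of $\xi$. If $\xi$ is
smooth, so is this path, because $\dot\gamma=\theta_\gamma^{-1}\xi$.

For general $\xi$ and $[a,b]\subset I$, put
$\xi^{a,b}_t=(b-a)\,\xi_{a+t(b-a)}$. The flow of this path is
$g^\xi_{a+t(b-a)}(g^\xi_a)^{-1}$. The path is a continuous linear function of
$\xi$, and for fixed $\xi$ it tends to $0$ with $b-a$, uniformly in $a$.
Applying the previous paragraph to all short intervals, we see that $g^\xi$ is
a $C^1$ path in $G$, smooth if $\xi$ is. Taking a fine subdivision of $I$, we
write the map $\xi'\mapsto g_1^{\xi'}$ near $\xi$ as a finite product of
smooth maps to $G$. This map is therefore smooth on all of $\cP$.

The right logarithmic derivative of $g^\xi$ is $q\circ\xi$, as we can check in
$\Diff(M)$. By (G3) and (G2), $G$ is regular. Conversely, the logarithmic
derivative of a smooth path in $G$ starting at the identity lifts by (G3) to a
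smooth path $\xi$ in $\g$, and the given path is then $g^\xi$. Finally,
$G(\g)$ is a path-connected subgroup containing a neighborhood of the
identity, so it is the identity component. This completes the proof of Theorem
\ref{thm:main}.\qed

\begin{rem}\label{rem:smooth}
Since $G(\g)$ is a connected Lie group, each of its elements is the time-one
flow of a \emph{smooth} path in $\g$.
\end{rem}

\section{The hamiltonian group}

Let $(M,\pi)$ be a compact Poisson manifold. A \textbf{hamiltonian isotopy} is
the flow of $\pi^\sharp dF_t$, where $F\in C^\infty(I\times M)$. A
\textbf{locally hamiltonian isotopy} is the flow of $\pi^\sharp\alpha_t$,
where $\alpha_t$ is a smooth path of closed $1$-forms. Their time-one maps
form the groups $\Ham(M,\pi)$ and $\Ham_{\mathrm{loc}}(M,\pi)$.

\begin{thm}\label{thm:ham}
For every compact Poisson manifold $(M,\pi)$, the groups $\Ham(M,\pi)$ and
$\Ham_{\mathrm{loc}}(M,\pi)$ are connected regular Fr\'echet--Lie groups
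acting smoothly on $M$. Their Lie algebras consist of the hamiltonian and the
locally hamiltonian vector fields, topologized as
\[
C^\infty(M)/\Cas(M,\pi)\qquad\text{and}\qquad
\Omega^1_{\mathrm{cl}}(M)/(\Omega^1_{\mathrm{cl}}(M)\cap\ker\pi^\sharp).
\]
Their smooth paths starting at the identity are exactly the hamiltonian and
the locally hamiltonian isotopies, respectively.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:main} and Remark \ref{rem:smooth} to the two Lie
algebras of Example \ref{ex:poisson}. By Hodge theory, the map $d$ from
functions to exact $1$-forms has a continuous linear right inverse. Hence a
smooth path of exact forms has a smooth path of primitives, and in the exact
case $\g/\z\cong C^\infty(M)/\Cas(M,\pi)$.
\end{proof}

\section{The closed subgroup theorem}

Let $H\subset\Diff(M)$ be a subgroup that is closed in the $C^\infty$
topology, and put
\[
\h=\{X\in\X(M):\exp(tX)\in H\text{ for all }t\in\R\}.
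\]
We call $H$ \textbf{infinitesimally transitive} if the elements of $\h$ span
every tangent space. By compactness, finitely many of them then do so.

\begin{thm}\label{thm:closed}
Let $H$ be a closed subgroup of $\Diff(M)$ that is normalized by the flows of
vector fields $Z_1,\dots,Z_m$ spanning every tangent space. (This holds if $H$
is infinitesimally transitive, or is a closed normal subgroup of such a
group.) Then $H$ is a regular Fr\'echet--Lie group with Lie algebra $\h$. A
map from a Fr\'echet manifold to $H$ is smooth if and only if it is smooth as
a map to $\Diff(M)$.
\end{thm}

We will check that $\h$ is admissible, with $V=TM$ and $\rho=\id$. The first
lemma is standard and holds for every closed subgroup.

\begin{lem}\label{lem:closed}
The set $\h$ is a closed linear subspace of $\X(M)$, invariant under $H$. The
flow of a continuous path in $\X(M)$ lies in $H$ at all times if and only if
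the path lies in $\h$.
\end{lem}

\begin{proof}
Clearly $\h$ is closed, and stable under scalars and under $H$. We use the
following fact (see \cite[Chapter 8]{AS}). Suppose that $X^\nu$ are piecewise
continuous paths in a bounded subset of $\X(M)$, and that
$\int_0^tX^\nu\to\int_0^tX$ uniformly in $t$. Then the flows of $X^\nu$
converge to that of $X$ in the $C^\infty$ topology.

For $X,Y\in\h$, rapid alternation between $2X$ and $2Y$ shows that $X+Y\in\h$.
Approximation by step functions shows that the flow of a continuous path in
$\h$ lies in $H$. Conversely, suppose that the flow $g_t$ of $X_t$ lies in
$H$. For $t<1$ and $\tau>0$, the elements $(g_{t+\tau/\nu}\,g_t^{-1})^\nu$ of
$H$ are time-one flows of paths converging uniformly to the constant path
$\tau X_t$. Hence $X_t\in\h$, and by continuity this also holds for $t=1$.
\end{proof}

The second lemma takes the place of Hodge theory. Its proof uses the principle,
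familiar from Beals's criterion \cite{Beals}, that an operator with bounded
iterated commutators preserves Sobolev spaces.

\begin{lem}\label{lem:projection}
Let $\h\subset\X(M)$ be a closed subspace invariant under the flows of vector
fields $Z_1,\dots,Z_m$ that span every tangent space. Let $\Pi$ be the
orthogonal projection onto the closure $\h_0$ of $\h$ in $L^2$. Then $\Pi$ is
bounded for each norm $\|\cdot\|_k$, $k\ge0$, and $\Pi(\X(M))=\h$.
\end{lem}

\begin{proof}
Fix indices $i_1,\dots,i_k$, and for $y\in\R^k$ put
\[
R_y=(\exp y_1Z_{i_1})^*\cdots(\exp y_kZ_{i_k})^* .
\]
This is a bounded invertible operator on $L^2$ with $R_y\h_0=\h_0$. Hence
$\Pi_y=R_y\Pi R_y^{-1}$ is the orthogonal projection onto $\h_0$ for the inner
product $(R_y^{-1}\cdot,R_y^{-1}\cdot)_{L^2}$. By a change of variables, this
inner product is $(\mu_y\cdot,\cdot)_{L^2}$, where $\mu_y$ is a positive
definite endomorphism of $TM$ depending smoothly on $y$. Therefore
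\[
\Pi_y=(\Pi\mu_y|_{\h_0})^{-1}\,\Pi\mu_y
\]
is a smooth function of $y$ for the operator norm on $L^2$.

For $X\in\X(M)$, apply $\partial_{y_1}\cdots\partial_{y_k}$ at $y=0$ to the
identity $R_y\Pi X=\Pi_yR_yX$. We find that the distribution
$\mathcal L_{Z_{i_1}}\cdots\mathcal L_{Z_{i_k}}\Pi X$ lies in $L^2$, with norm
$\lesssim\|X\|_k$. Since the $Z_i$ span $TM$, their iterated Lie derivatives
of order at most $k$ control the $k$-th Sobolev norm. This proves the first
statement, and it shows that $\Pi(\X(M))=\h_0\cap\X(M)$.

It remains to see that every smooth $X\in\h_0$ lies in $\h$. Take
$(i_1,\dots,i_k)=(1,\dots,m)$, choose $\chi\in C_c^\infty(\R^m)$ with integral
$1$, and put $J_\varepsilon=\int\chi(y)R_{\varepsilon y}\,dy$. This operator
preserves the closed subspace $\h$. Write $R_y=\varphi_y^*$. For small
$\varepsilon>0$ and all $x\in M$, the map $y\mapsto\varphi_{\varepsilon y}(x)$
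is a submersion near the support of $\chi$. Thus $J_\varepsilon$ has a smooth
kernel, and it maps $L^2$ continuously to $\X(M)$. It follows that
$J_\varepsilon\h_0\subset\h$. Since $J_\varepsilon X\to X$ in $\X(M)$ as
$\varepsilon\to0$, we conclude that $X\in\h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The flows of the $Z_i$ normalize $H$, so they preserve $\h$. Lemmas
\ref{lem:closed} and \ref{lem:projection} give (A1) and (A3), and (A2) is
clear because $\z=0$. By Lemma \ref{lem:closed}, $H$ contains $G(\h)$ and
preserves $\h$. Theorem \ref{thm:main} thus makes $H$ a regular Lie group with
Lie algebra $\h$, smoothly included in $\Diff(M)$.

Let $\psi$ be a smooth map from a convex open subset of a Fr\'echet space to
$\Diff(M)$, with values in $H$. Fix a point $x_0$ in its domain, and let
$\xi(x)$ be the right logarithmic derivative of
$t\mapsto\psi(x_0+t(x-x_0))$. By Lemma \ref{lem:closed}, this is a path in
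$\h$, and it depends smoothly on $x$. By regularity,
$\psi(x)=g_1^{\xi(x)}\psi(x_0)$ is smooth as a map to $H$.
\end{proof}

\begin{cor}
Let a compact manifold carry any collection of tensor fields, subbundles of
tensor bundles, and affine connections. If the vector fields whose flows
preserve the collection span every tangent space, then the diffeomorphisms
preserving it form a regular Fr\'echet--Lie group, with these vector fields as
its Lie algebra.
\end{cor}

\begin{proof}
Preserving any one of these objects is a closed condition in $\Diff(M)$.
\end{proof}

\end{document}
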